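\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Att}{\mathcal{A}}
\newcommand{\Rot}{\mathcal{R}}
\newcommand{\Q}{\mathcal{Q}}
\begin{document}
\title{On Limits of Julia Sets of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When rational maps $f_n$ of degree $d$ converge to a map $f$ of the same degree, their Julia sets may converge to a set larger than $J(f)$. We describe every such limit, with no assumption on $f$ or on the sequence. It is the Julia set of a finite or infinite tower of horn maps over $f$, together with the preimages of the complement of one round disk or annulus in each rotation domain of the tower. If the tower has no rotation domain, it also accounts for every non-constant limit of iterates of the $f_n$.\newline
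The appendix treats arbitrary perturbations of a parabolic point of any multiplicity. Along a subsequence, each attracting petal either traps its orbits or is carried to a repelling petal by a Lavaurs map, and the resulting return maps converge.
\end{abstract}
{\footnotesize 2020 Mathematics Subject Classification: 37F10, 37F25, 37F46, 37F75.}

\section{Introduction}
We study sequences of rational maps $f_n$ of degree $d\geq 2$ which converge uniformly on $\Ch$ to a rational map $f$. Along a subsequence, the Julia sets $J(f_n)$ converge in the Hausdorff metric to a set $L\supset J(f)$. The inclusion can be strict when $f$ has a parabolic cycle or a rotation domain. The problem of describing the sets $L$ goes back to Douady \cite{Do}. Its companion, by analogy with Kleinian groups, is to describe the \emph{geometric limit} of the sequence, that is, the local limits of iterates $f_n^{j_n}$. We will prove that both are governed by a tower of horn maps over $f$.

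Douady and Lavaurs \cite{Do,La} described one step of this phenomenon, and Shishikura \cite{Sh} expressed it through return maps on cylinders. Epstein \cite{E1,E2} introduced towers as models for geometric limits and developed their dynamics. For quadratic polynomials, towers underlie Hubbard's parabolic blow-ups \cite{H} and the work of Kapiamba \cite{K}. Oudkerk \cite{O} studied Lavaurs maps and strong convergence at points with several petals by means of well behaved perturbations. Conditions under which $L=J(f)$ were given by McMullen \cite{Mc} and by Buff and Tan Lei \cite{BT} for geometrically finite maps, and by Wang \cite{W} for certain typical perturbations. To our knowledge, no description of $L$ was available for arbitrary sequences of rational maps. The difficulty is that parabolic points of any multiplicity, perturbed in any way, may appear at infinitely many successive scales.

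We begin with the definitions needed to state the results. For the local theory of parabolic points, see \cite{Mi}.

\subsection{Trapped and Open Petals}
Let $\zeta$ be a parabolic periodic point of a holomorphic map $F$, and let $F_n\to F$ near its cycle. Let $p$ be the least integer such that $g=F^p$ fixes $\zeta$ with derivative $1$, and put $g_n=F_n^p$. An attracting petal at $\zeta$ has a Fatou coordinate $\varphi$, with $\varphi\circ g=\varphi+1$. A repelling petal is parametrized by a univalent map $\Psi$ of a left half-plane, with $\Psi(w+1)=g(\Psi(w))$. Petals are taken small, and petals with the same direction are identified.

\begin{definition}\label{open}
An attracting petal $a$ is \emph{trapped} if for each compact $C\subset a$ and each neighborhood $V$ of $\zeta$ there is $j_0$ such that, for large $n$, we have $g_n^j(C)\subset V$ for all $j\geq j_0$.

It is \emph{open} if there are integers $m_n\to\infty$ and a parametrization $\Psi$ of a repelling petal at $\zeta$ with the following property. For each such $C$ and $V$ there is $j_0$ such that, for large $n$, we have $g_n^j(C)\subset V$ for $j_0\leq j\leq m_n-j_0$, and
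\[
g_n^{m_n-j}\longrightarrow \Psi(\varphi-j)\quad\text{uniformly on $C$, for each fixed } j\geq j_0 .
\]
\end{definition}

The two cases exclude each other, and an open petal determines its repelling petal. These notions are respected by $F$, since $F_n$ commutes with $g_n$.

\subsection{Towers}
A \emph{level} consists of a finite disjoint union of spheres $X$ with finitely many marked points called \emph{ends}, a holomorphic map $F:W\to X$ on an open set $W\subset X$, and a sequence of perturbations $F_n$. We write $X^*$ for $X$ minus its ends, and $W^\circ$ for $W$ minus the non-periodic ends. Each compact subset of $W^\circ$ must lie in the domain of $F_n$ for large $n$, with $F_n\to F$ uniformly on it. Level $0$ is $X=W=\Ch$, $F=f$, $F_n=f_n$, with no ends.

Suppose that a level has finitely many attracting petals, each trapped or open. Let $B$ be the union of the basins of the open petals. If $B=\emptyset$ we stop. Otherwise we choose one petal in each cycle of open petals and form the next level.
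\begin{itemize}
\item $X'$ is the disjoint union of the cylinders $\C/\Z$ of the chosen petals, each compactified by two ends.
\item $\Phi:B\to X'^*$ is the projection $\varphi\circ F^j \bmod 1$. It is onto, and $\Phi\circ F=\Phi$.
\item $\psi$ denotes any germ from $X'^*$ to $X^*$ obtained by lifting a cylinder locally to a left half-plane and applying the map $\Psi$ of Definition \ref{open}.
\item $F'=\Phi\circ\psi$ is the \emph{horn map}, defined on $W'\cap X'^*=\psi^{-1}(B)$. It does not depend on the branch $\psi$.
\end{itemize}
Near an end, $\psi$ takes values in the basin of an attracting petal adjacent to the repelling one. If that petal is open, then $F'$ extends univalently to the end and maps it to an end, and we include the end in $W'$. Otherwise a neighborhood of the end misses $W'$. The perturbations $F'_n$ are the return maps of Proposition \ref{return}.

We will see that, along a subsequence, this step can be repeated until it stops, or forever. The resulting sequence $\T$ of levels $(X_k,W_k,F_k,F_{k,n})$, with the data $B_k,\Phi_k,\psi_k$, is the \emph{tower} of $(f_n)$. We put $\Pi_{m,k}=\Phi_{k-1}\circ\dots\circ\Phi_m$ and $\Pi_k=\Pi_{0,k}$.

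\subsection{Chains and Limits}
A \emph{chain} is a finite composition of germs of the maps $F_k$, $\Phi_k$, $\psi_k$ at points other than ends. The chains from $\Ch$ to $\Ch$ include the iterates of $f$ and the Lavaurs maps $\psi_0\circ\Phi_0$. We define three subsets of $\Ch$.
\begin{itemize}
\item The \emph{Julia set} $J(\T)$ is the closure of the set of points sent into $J(f)$ by some chain.
\item $\Att$ is the set of points sent by some chain into an attracting basin, or into the basin of a trapped petal, of some $F_k$.
\item $\Rot$ is the set of points sent by some chain into a \emph{rotation domain of $\T$}, that is, a Siegel disk or Herman ring of some $F_k$.
\end{itemize}

\begin{theorem}\label{main}
Let $f_n\to f$ be rational maps of degree $d\geq2$ with $J(f_n)\to L$. After passing to a subsequence, the tower $\T$ is defined and $\Ch=J(\T)\cup\Att\cup\Rot$. Each rotation domain $\Delta$ of $\T$ has a subset $\Delta^s$, which is empty, an invariant subdisk (if $\Delta$ is a disk), or an invariant subannulus (if $\Delta$ is a ring), such that
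\[
L=J(\T)\cup\{z \mid \gamma(z)\in\Delta\setminus\Delta^s\text{ for some chain $\gamma$ and some }\Delta\}.
\]
In particular, $L=J(\T)$ if $\T$ has no rotation domain.
\end{theorem}

\begin{theorem}\label{geom}
In the same setting, every chain from $\Ch$ to $\Ch$ is a limit of iterates $f_n^{t_n}$. Conversely, let $h$ be a non-constant locally uniform limit of iterates $f_n^{j_n}$ on a domain $U$, along a subsequence. If $U\not\subset\Rot$, then $h$ is the analytic continuation of a chain.
\end{theorem}

\begin{remark}
We do not determine which towers and which sets $\Delta^s$ occur over a given $f$, and we do not classify the limits $h$ with $U\subset\Rot$.
\end{remark}

\section{Analytic Structure of the Tower}
Let $S_0$ be the set of critical values of $f$, and let $S_{k+1}$ consist of $\Phi_k(S_k\cap B_k)$ and the ends of $X_{k+1}$. Ends have finite orbits, so they lie in no parabolic basin. Hence $S_k\cap X_k^*$ consists of at most $2d-2$ points $\Pi_k(v)$, $v\in S_0$. The covering properties below are due to Epstein (\cite{E1}, see also \cite{BEE}). A covering is allowed to be empty over some spheres.

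\begin{proposition}\label{structure}
Along a subsequence the tower is defined, and for each $k$:
\begin{itemize}
\item[i.] $F_k$ is a covering over $X_k\setminus S_k$, and $\Phi_k$ is a covering over $X_{k+1}\setminus S_{k+1}$;
\item[ii.] $X_k\setminus B_k$ and, for $k\geq1$, $X_k\setminus W_k$ meet every sphere of $X_k$ and have no isolated points.
\end{itemize}
\end{proposition}
\begin{proof}
Assume that level $k$ is defined and that the statements on $F_k$ and $W_k$ hold. We drop the index. No iterate of $F$ is locally the identity. Indeed, for $k\geq 1$ a component of its domain would then be equal to its image, which is cofinite in a sphere, contrary to ii.

Consider the projection of a parabolic basin to its cylinder. A small disk which misses the projection of $S$ lifts univalently to the petal, and all further pullbacks by $F$ are univalent. So the projection is a covering away from the image of $S$. If $S$ missed the basin, we would get a non-constant map from $\C$ into the basin, which omits infinitely many points of each sphere. Thus there are finitely many petals. By Theorem \ref{dichotomy} they are all trapped or open along a subsequence, and Proposition \ref{return} completes the next level.

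Let $E'\subset X'\setminus S'$ be a small disk, let $E$ be a component of $\Phi^{-1}(E')$, and let $\Psi(w)\in E$. The branches of $g^{-j}$ sending $\Psi(w)$ to $\Psi(w-j)$ are univalent on $E$ with values in $B$. By the theorems of Montel and Hurwitz they converge to the constant $\zeta\notin B$. So they send each compact subset of $E$ into the repelling petal for large $j$, and they give an inverse branch of $F'$ on $E'$. This proves i.

An isolated point of $X\setminus B$ would either have all iterates defined and normal near it, and so lie in $B$, or be mapped to an isolated point of $X\setminus W$. So there is none, and hence $X'\setminus W'$ has none. If a cylinder were contained in $W'$, then $\Psi$ would extend to a non-constant map $\C\to B$, which is impossible. This proves ii. A diagonal subsequence serves for all levels.
\end{proof}

Let $O_0$ be the Fatou set of $f$. For $k\geq1$, let $O_k$ be the interior of the set where all iterates of $F_k$ are defined. They are normal there by Montel's theorem, so $B_k$ is a union of components of $O_k$. We use the following extension of Sullivan's theorem \cite{Su}.

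\begin{theorem}[Epstein \cite{E1}; see also {\cite[\S1]{As}}]
Let $R$ be a holomorphic map from an open subset of $\Ch$ to $\Ch$, not an automorphism. Suppose that $R$ is nowhere locally constant, has no isolated removable singularity, and is a covering over the complement of a finite set. Then each Fatou component on which all iterates are defined is eventually mapped into an attracting basin, a parabolic basin, a Siegel disk, or a Herman ring.
\end{theorem}

The conclusion holds for every component of $O_k$. Indeed, its orbit visits some sphere $Y$ infinitely often, and we apply the theorem to the first return map to $Y$. The domain of this map has no isolated boundary point by Proposition \ref{structure}. The map is a covering away from the finitely many points at which orbits from $S_k$ first enter $Y$.

Let $J_k\subset X_k^*$ be the closure of the set of points sent into $J(f)$ by some chain, so that $J_0=J(\T)$. Chains are open maps, so they preserve the complements of the sets $J_k$.

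\begin{lemma}\label{boundary}
In $X_k^*$, the boundaries of $W_k$, $O_k$ and $B_k$ lie in $J_k$. A point of $X_k^*\setminus J_k$ lies in $O_k$ or has an iterate outside $W_k$.
\end{lemma}
\begin{proof}
This is clear for $k=0$. For $k\geq1$, the germs $\psi_{k-1}$ send $\partial W_k$ into $\partial B_{k-1}$, so $\partial W_k\cap X_k^*\subset J_k$ by induction. The iterates of a disk in $X_k^*\setminus J_k$ therefore miss $\partial W_k$. Either all of them lie in $W_k$, or one is disjoint from $W_k$. The remaining claims follow.
\end{proof}

\subsection{Lifting Orbits}
We now transfer information on perturbed orbits from one level to the one before it.

\begin{definition}
A sequence $t_n\in\{0,1,\dots,\infty\}$ is \emph{admissible} at $x\in X^*$ if there are a neighborhood $U$ of $x$ and a compact $K\subset W^\circ$ such that, for large $n$, we have $F_n^j(U)\subset K$ for $j<t_n$, and the maps $F_n^j|_U$, $j\leq t_n$, together form a normal family. It is \emph{tame} if, in addition, each subsequential limit of maps $F_n^{j_n}$ with $j_n\leq t_n$ is constant or a chain near $x$.

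A point $x\in X^*$ is \emph{unstable} if, along a subsequence, there are $x_n\to x$ and finite $t_n$ such that the points $F_n^j(x_n)$, $j<t_n$, lie in a fixed compact subset of $W^\circ$, the points $F_n^{t_n}(x_n)$ lie in a compact subset of $X^*$, and $\|DF_n^{t_n}(x_n)\|\to\infty$.
\end{definition}

If $t_n$ is admissible at $x$, if $F_n^{t_n}\to\gamma$, and if $s_n$ is admissible at $\gamma(x)$, then $t_n+s_n$ is admissible at $x$. The same holds for tameness.

\begin{lemma}\label{lift}
Let $x\in B$. In i--iii, let $l_n$ be admissible at $\Phi(x)$.
\begin{itemize}
\item[i.] If $l_n=\infty$, then $t_n=\infty$ is admissible at $x$.
\item[ii.] If $(F'_n)^{l_n}\to\gamma$ and $\gamma(\Phi(x))\in X'^*$, then for each branch $\psi$ there is an admissible $t_n$ at $x$ with $F_n^{t_n}\to\psi\circ\gamma\circ\Phi$.
\item[iii.] In both cases, $t_n$ is tame if $l_n$ is.
\item[iv.] If $\Phi(x)$ is unstable and $D\Phi(x)\neq0$, then $x$ is unstable.
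\end{itemize}
\end{lemma}
\begin{proof}
We apply Proposition \ref{return} to a small closed disk $U$ around $x$. Normality follows from Montel's theorem, and i is immediate. For ii, choose holomorphic lifts $u_n$ of $(F'_n)^{l_n}\circ\Phi_n|_U$ converging to the lift which defines $\psi$. The time in Proposition \ref{return} is locally constant, so $F_n^{t_n}=\Psi_n\circ u_n$ on all of $U$ for a single $t_n$. For iv, differentiate the same identity, which holds near each relevant point.

For iii, let $F_n^{j_n}\to h$ near $x$, with $j_n\leq t_n$. If $h(x)$ is a parabolic periodic point, then $h$ is constant. Otherwise, by Hurwitz's theorem, an orbit from $U$ would hit one of the periodic points of $F_n$ into which $h(x)$ splits, and Proposition \ref{return} excludes this.

Now suppose that $h(x)$ is not parabolic. If $j_n$ is bounded, then $h$ is an iterate of $F$. If not, Proposition \ref{return} shows that, along a subsequence, $j_n$ is at bounded distance from the last time of some passage, say number $i_n\leq l_n$, and that $(F'_n)^{i_n}(\Phi_n(x))$ stays away from the ends. We may assume that $(F'_n)^{i_n}\to\gamma_1$, a constant or a chain. By ii, $h=F^b\circ\psi\circ\gamma_1\circ\Phi$ for some branch $\psi$ and some $b\geq0$.
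\end{proof}

\begin{corollary}\label{chains}
Each chain from $\Ch$ to $\Ch$ is a limit of $f_n^{t_n}$ with $t_n$ tame. If a chain sends $z\in\Ch$ to a point at which $\infty$ is admissible (resp. tame), then $\infty$ is admissible (resp. tame) at $z$.
\end{corollary}
\begin{proof}
Call a chain from $X_k$ to $X_k$ a \emph{$k$-loop} if it uses only levels $\geq k$. A $k$-loop is a composition of germs $F_k$ and $\psi_k\circ\gamma\circ\Phi_k$, where $\gamma$ is a $(k+1)$-loop. By Lemma \ref{lift} and induction on the length, it is a limit of $F_{k,n}^{t_n}$ with $t_n$ tame. For the second claim, cut the chain at its last visit to each level. This writes it as $\gamma_k\circ\Phi_{k-1}\circ\dots\circ\Phi_0\circ\gamma_0$, with $\gamma_i$ an $i$-loop, and Lemma \ref{lift} applies again.
\end{proof}

\section{No Infinite Descent}
In an infinite tower, an open set might a priori fall into an open basin at every level. We show that this does not happen. Epstein \cite{E1} proves results of this kind for his towers. We give a direct proof of the statement we need, which ends with a dual form of Sullivan's argument.

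Let $N_k$ be the interior of the set where all $\Pi_{k,l}$, $l>k$, are defined. Then $N_k=\Phi_k^{-1}(N_{k+1})=F_k^{-1}(N_k)$.

\begin{theorem}\label{descent}
If $\T$ is infinite, then $N_0=\emptyset$.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{loops}
For $k\geq1$, every closed curve in $B_k$ is null-homotopic in $X_k^*$. For $k\geq 0$, no component of $N_k$ is periodic under $F_k$.
\end{lemma}
\begin{proof}
A path in $B_k$ from $x$ to $F_k^j(x)$, $j\geq1$, projects to an essential closed curve in $X_{k+1}^*$, as one sees by iterating it into a petal. An essential closed curve in $W_{k+1}\cap X_{k+1}^*$ lifts by $\psi_k$ to such a path, so its image under $F_{k+1}$ is essential. But a closed curve in $B_{k+1}$ is eventually mapped into a petal, which is a simply connected subset of $X^*_{k+1}$. This proves the first claim. A periodic component of $N_k$ would contain a path as above, with projection in $N_{k+1}\subset B_{k+1}$.
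\end{proof}

\begin{lemma}\label{fill}
There is $\rho\in(0,1)$, independent of $k\geq1$, with the following property. If $h$ is a holomorphic map from a neighborhood of $\overline\D$ to $X_k^*$ which sends $A=\{\rho\leq|u|\leq1\}$ into $B_k$, then $h(\overline\D)\subset B_k$. The same holds with $N_k$ in place of $B_k$.
\end{lemma}
\begin{proof}
We may assume $h$ is non-constant. We first prove the claim for $k=0$, assuming also that $h(\overline\D)$ has spherical diameter less than $1$. Choose $\delta<1$ so that $f$ maps sets of diameter at most $\delta$ to sets of diameter less than $1$. By the Schwarz lemma, for $\rho$ small, every holomorphic map $A\to\Ch\setminus J(f)$ sends the boundary of $E=\{|u|\leq\sqrt\rho\}$ to a set of diameter less than $\delta/2$. So if $f^jh(E)$ has diameter less than $1$, it has diameter at most $\delta$ by the maximum principle. By induction this holds for all $j$. Hence $h(\overline\D)$ lies in the Fatou set and, being connected, in $B_0$.

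Now let $k\geq1$. A lift $\psi_{k-1}\circ h$ maps $\overline\D$ into a small repelling petal and $A$ into $B_{k-1}$. By induction its image lies in $B_{k-1}$, so $h(\overline\D)\subset W_k$. The map $F_k\circ h$ satisfies the same hypothesis as $h$. Therefore $h(\D)\subset O_k$, and so $h(\overline\D)\subset B_k$. For $N_k$, apply this successively to the maps $\Pi_{k,l}\circ h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
Suppose $U_0$ is a component of $N_0$, and let $U_k$ be the component of $N_k$ containing $\Pi_k(U_0)$.

\emph{Step 1: the maps $\Phi_k:U_k\to U_{k+1}$ are eventually coverings.} The set of $v\in S_0$ with $\Pi_k(v)\in U_k$ increases with $k$, so it is constant for $k\geq m$, for some $m\geq1$. Fix $k\geq m$, and let $U^j$ be the component of $N_k$ containing $F_k^j(U_k)$. If $U^j$ contains a point $\Pi_k(v)$ of $S_k$, then $\Pi_{k+1}(v)\in U_{k+1}$, so $U^j=U_k$. By Lemma \ref{loops} this forces $j=0$. Hence all the maps $F_k^j:U_k\to U^j$ are coverings. Let $E\Subset U_{k+1}$ be a disk and let $x\in U_k\cap\Phi_k^{-1}(E)$. For large $j$, the point $F_k^j(x)$ lies in a univalent lift of $E$ to a petal. This lift is contained in $U^j$, so it pulls back univalently to $x$. This proves the claim.

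\emph{Step 2: the limit surface.} Write $U_k=\D/\Gamma_k$ for $k\geq m$, with $\Gamma_k$ increasing torsion-free Fuchsian groups, and let $\Gamma$ be their union. We claim that $\Gamma$ is discrete. If some $\Gamma_k$ is non-abelian, this follows from J\o rgensen's theorem that a non-elementary group is discrete when its two-generator subgroups are \cite[Theorem 5.4.2]{Bea}. If all $\Gamma_k$ are abelian and they do not stabilize, then the $U_k$ are annuli whose moduli are infinite or tend to infinity. By Lemma \ref{loops} they lift univalently to $\C$. For large $k$ the lift contains an essential round annulus with ratio of radii $\rho$. Lemma \ref{fill} then makes the core curve null-homotopic in $U_k$, which is absurd.

So $\Sigma=\D/\Gamma$ is a Riemann surface, with compatible coverings $\pi_k:U_k\to\Sigma$. It is not of finite conformal type. Otherwise $\Gamma$ would be finitely generated and some $U_k$ would be a sphere minus finitely many points, contrary to Proposition \ref{structure}. Hence the space $\Q(\Sigma)$ of integrable holomorphic quadratic differentials has infinite dimension.

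\emph{Step 3: a dimension count.} Let $Y$ be the sphere containing $U_m$, and put $N=N_m\cap Y$. The maps $\pi_k\circ\Pi_{m,k}$ define a map $\pi$ to $\Sigma$ on the increasing union of the sets $Y\cap\Pi_{m,k}^{-1}(U_k)\subset N$. Push-forward by $\pi$ is an operator $\Theta$ on $\Q(N)$ which does not increase the $L^1$ norm. Push-forward by a covering of hyperbolic surfaces is onto \cite{GL}. Using differentials supported in $U_m$, we see that the image of $\Theta$ contains $\Q(\Sigma)$.

Let $\Lambda\subset Y$ be the set where some $\Pi_{m,k}$ is undefined, so that $N=Y\setminus\overline\Lambda$. Bers' approximation theorem \cite{Be,GL} says that the integrable rational quadratic differentials with poles in $\Lambda$ are dense in $\Q(N)$. Such a differential $q$ is holomorphic on the domain of $\Pi_{m,k}$ for large $k$. By Proposition \ref{structure}, $(\Pi_{m,k})_*q$ then lies in $\Q(X_k\setminus S_k)$, which has dimension at most $2d-2$. Moreover
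\[
\Theta q=\lim_{k\to\infty}(\pi_k)_*\Big(\big((\Pi_{m,k})_*q\big)\big|_{U_k}\Big)\quad\text{in }L^1 .
\]
So any $2d-1$ such differentials have linearly dependent images. By density $\Theta$ has rank at most $2d-2$, a contradiction.
\end{proof}

\begin{corollary}\label{tri}
$\Ch=J(\T)\cup\Att\cup\Rot$.
\end{corollary}
\begin{proof}
Let $z$ lie in a disk $U$ disjoint from $J(\T)$. By Lemma \ref{boundary}, each $\Pi_k(U)$ which is defined lies in $B_k$ or misses it. By Theorem \ref{descent}, $x=\Pi_k(z)\notin B_k\cup J_k$ for some $k$. If $x\in O_k$, then $z\in\Att\cup\Rot$ by Epstein's theorem. Otherwise $k\geq1$ and an iterate $x'$ of $x$ lies outside $W_k$. Then $\psi_{k-1}(x')\notin B_{k-1}\cup J_{k-1}$, and we repeat the argument at level $k-1$. The process stops at level $0$ at the latest.
\end{proof}

\section{Limits of Iterates and of Julia Sets}
Let $h$ be a non-constant limit of iterates $f_n^{t_n}$ near $z$. Since $J(f_n)$ is completely invariant, Hurwitz's theorem gives
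\begin{equation}\label{inv}
z\in L\iff h(z)\in L .
\end{equation}
By Corollary \ref{chains} this applies to chains, so $J(\T)\subset L$.

The sequence $\infty$ is tame at every non-end point of an attracting basin or of the basin of a trapped petal, since there all limits with $j_n\to\infty$ are constant. By Corollary \ref{chains} it is tame on $\Att$. A point of $\Ch$ where $\infty$ is admissible has a neighborhood in the Fatou set of $f_n$ for all large $n$. Therefore $\Att\cap L=\emptyset$. Conversely, near a point outside $L$ the iterates of all $f_n$, $n$ large, form a normal family, because they omit three persistent repelling periodic points.

\begin{proof}[Proof of Theorem \ref{geom}]
The first claim is in Corollary \ref{chains}. By Corollary \ref{tri}, $U$ meets $\Att$ or $J(\T)$. At a point of $\Att$, the map $h$ is a chain by tameness. Otherwise there are $z\in U$ and a chain $\gamma=\lim f_n^{t_n}$, with $t_n$ tame, such that $\gamma(z)\in J(f)$. Moving $z$ slightly, we may assume that $\gamma(z)$ is a repelling periodic point and $D\gamma(z)\neq0$. Choose $z_n\to z$ mapped by $f_n^{t_n}$ to the continuation of this point. The derivative of $f_n^{j_n}$ at $z_n$ is bounded, so $j_n\leq t_n+b$ for some constant $b$. Since $t_n+b$ is tame, $h$ is a chain at $z$.
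\end{proof}

\subsection{Rotation Domains}
Put $L_k=\Pi_k(L)\subset X_k^*$. If $\Pi_k(z)=x$ and $c$ is a chain from $x$ to $\Ch$, then $z\in L$ if and only if $c(x)\in L$, by \eqref{inv}. It follows that the sets $L_k$ are closed in $X_k^*$ and that every chain preserves both them and their complements. They contain $J_k$. By Lemma \ref{lift}.iv and induction, they contain all unstable points.

\begin{proposition}\label{rot}
Let $\Delta$ be a rotation domain of $F_k$. There is a set $\Delta^s$ as in Theorem \ref{main} with $\Delta\cap L_k=(\Delta\setminus\Delta^s)\cap X_k^*$. The sequence $\infty$ is admissible on $\Delta^s\cap X_k^*$.
\end{proposition}
\begin{proof}
Let $q$ be the period of $\Delta$, and put $R_n=F_{k,n}^q$. We identify $\Delta$ with a bounded round disk or annulus on which $F_k^q$ is a rotation. Then $\Delta\cap L_k$ is a union of concentric circles. Let $M$ be a component of $(\Delta\cap X_k^*)\setminus L_k$. By Lemma \ref{boundary}, $M$ and $F_k(M)$ are components of $X_k^*\setminus L_k$. Take closed concentric annuli $A\subset\operatorname{int}K$, with $K\subset M$. Let $\hat K$ be $K$ if $\Delta$ is a ring, and $K$ with its hole filled if $\Delta$ is a disk. We claim that for large $n$,
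\begin{equation}\label{stay}
R_n^l(A)\subset\hat K\quad\text{for all } l\geq0 .
\end{equation}

Suppose this fails along a subsequence, and let $l_n$ be the first time with $R_n^{l_n}(A)\not\subset K$. No point of $A$ is unstable, so the derivatives of $R_n^{l_n}$ are bounded on $A$. We may assume that these maps converge uniformly on $A$. The limit commutes with an irrational rotation, so it is $x\mapsto\lambda x$. The annulus $\lambda A$ lies in $K$ and meets $\partial K$, hence $|\lambda|\neq1$.

We show that $\lambda M\subset M$. Choose $x\in\operatorname{int}A$ on an open ray from $0$ which misses $S_k$, and choose $z\in\Pi_k^{-1}(x)$. Let $c$ be a branch of $\psi_0\circ\dots\circ\psi_{k-1}$ at $\lambda x$, or $c=f$ if $k=0$. From $\Phi_j\circ\psi_j=F_{j+1}$ and $\Phi_j\circ F_j=\Phi_j$ we get $\Pi_k\circ c=F_k$. By Lemma \ref{lift}.ii, $h=c\circ(\lambda\Pi_k)$ is a limit of iterates of $f_n$ near $z$. By normality, the convergence extends to the component $V$ of $\Ch\setminus L$ containing $z$. By \eqref{inv}, $h(V)$ misses $L$. By Lemma \ref{boundary}, $\Pi_k$ is then defined on all of $h(V)$ and maps it into $F_k(M)$.

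Let $\beta$ be a compact radial path in $M\setminus\{0\}$ starting at $x$. It lifts by $\Pi_k$ to a path $\tilde\beta$ in $V$ starting at $z$. As long as $\lambda\beta$ remains in $M$, we have
\[
F_k(\lambda\beta(t))=\Pi_k(h(\tilde\beta(t))).
\]
The right side stays in a compact subset of $F_k(M)$, so $\lambda\beta$ never reaches $\partial M$. Thus $\lambda M\subset M$.

It follows that $|\lambda|<1$ and that $\Delta$ is a disk. By the maximum principle, $R_n^{l_n}$ maps the disk obtained by filling $A$ into itself, and the intermediate images lie in $\hat K$. So \eqref{stay} holds along our subsequence, a contradiction.

If $\Delta$ is a disk, \eqref{stay} and the maximum principle keep the orbit of the disk enclosed by $A$ in $\hat K$. If $\Delta$ is a ring, take two such annuli $A$, possibly from different components $M$. The maximum principle for $R_n^l$ and $1/R_n^l$ keeps the orbit of the region between them in a compact subset of $\Delta$. In both cases $\infty$ is admissible on these regions, so they miss $L_k$ by Corollary \ref{chains}. Hence there is at most one component $M$, and it has the stated form, apart from its center if that is an end.
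\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The tower exists by Proposition \ref{structure}, and $\Ch=J(\T)\cup\Att\cup\Rot$ by Corollary \ref{tri}. We have $J(\T)\subset L$ and $\Att\cap L=\emptyset$. If a chain $\gamma$ sends $z$ into a rotation domain $\Delta$ of $F_k$, then $z\in L$ if and only if $\gamma(z)\in L_k$. By Proposition \ref{rot}, this means $\gamma(z)\notin\Delta^s$.
\end{proof}

\begin{corollary}
If $\T$ has no rotation domain, then the geometric limit of $(f_n)$ determines $L$. Namely, $L$ is the closure of the union of the sets $h^{-1}(J(f))$, over all non-constant limits $h$ of iterates.
\end{corollary}
\begin{proof}
This closure contains $J(\T)=L$ by Theorem \ref{geom}, and it lies in $L$ by \eqref{inv}.
\end{proof}

\appendix
\section{Appendix: Petals are Trapped or Open}
The main result of this appendix needs no hypothesis on the perturbation.

\begin{theorem}\label{dichotomy}
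Let $g_n\to g$ near $0$, where $g(z)=z+cz^{\nu+1}+\cdots$, $c\neq0$, $\nu\geq1$. Along a subsequence, every attracting petal of $g$ is trapped or open.
\end{theorem}

Its statement overlaps with Oudkerk's work \cite{O}. We compare $g_n$ with a flow, an idea of Douady developed in \cite{Sh,O,PZ}; approximations of high order along the fixed points are used by Rib\'on \cite{R}. Following orbits in rectifying coordinates, inside a protective neighborhood of a separatrix, is a technique of \cite{BT} and of Dias and Tan Lei \cite[Appendix]{Di}. There the neighborhood is a sector. Here only a strip is available, and we control the errors by its area.

\subsection{Model Vector Fields}
\begin{lemma}\label{model}
There are a disk $D$ around $0$ and polynomial vector fields $\xi_n\to\xi=(cz^{\nu+1}+\cdots)\frac{d}{dz}$ with the following properties for large $n$. The zeros of $\xi_n$ in $D$ are the fixed points of $g_n$. For $z\in D$, the point $g_n(z)$ is the image of $z$ under the flow of $\xi_n$ for a complex time $1+\varepsilon_n(z)$, where $\varepsilon_n$ is holomorphic and
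\begin{equation}\label{err}
|\varepsilon_n|\leq C|\xi_n|^2 .
\end{equation}
The same holds for $g$ and $\xi$. If $g_n=F_n^p$ and the fields are constructed at each point of the cycle, then
\begin{equation}\label{sym}
F_n^*(dz/\xi_n)=(1+O(|\xi_n|^2))\,dz/\xi_n .
\end{equation}
\end{lemma}
\begin{proof}
Let $P_n\to z^{\nu+1}$ be the monic polynomial whose zeros are the fixed points of $g_n$ near $0$, with multiplicity. Composition with $g_n$ is an automorphism $C_n$ of the algebra of holomorphic functions modulo $P_n^3$. In the basis $1,z,\dots,z^{3\nu+2}$, these automorphisms converge to a unipotent one. Their eigenvalues are thus close to $1$, so the principal logarithms $\log C_n$ are derivations, and they converge. Let $\xi_n$ be the polynomial representing $(\log C_n)(z)$.

Since $C_n$ is the identity modulo $P_n$, the polynomial $P_n$ divides $\xi_n$. The quotients converge to a function equal to $c$ at $0$, so $|\xi_n|$ and $|P_n|$ are comparable on a small disk $D$. The time-one map of $\xi_n$ induces $C_n$, so it agrees with $g_n$ modulo $P_n^3$. By the maximum principle the difference is $O(|\xi_n|^3)$. Integrating $dz/\xi_n$ between the two image points gives $\varepsilon_n$ and \eqref{err}. Finally, $F_n$ intertwines the automorphisms $C_n$ at consecutive points of the cycle, and hence their logarithms. So $\frac{dF_n}{dz}\,\xi_n\equiv\xi_n\circ F_n$ modulo $P_n^3$, which is \eqref{sym}.
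\end{proof}

We use the standard phase portrait of $\xi$ in a small disk $D$. For each attracting direction $a$ and repelling direction $r$, choose points $z_a$ and $z_r$ near $0$. Let $w_a$ and $w_r$ solve $w'=\xi(w)$ with these initial values. We can arrange that:
\begin{itemize}
\item $w_a$ is univalent on $\{\Re Z>-10\}$ and $w_r$ on $\{\Re Z<10\}$, with values so small that $|\varepsilon_n|<1/100$ there for large $n$;
\item the real trajectories of $z_a$ in backward time and of $z_r$ in forward time leave $\overline D$;
\item the forward trajectory of $z_a$ misses the lines $w_r(i\mathbb R)$.
\end{itemize}

\subsection{Following a Separatrix}
\begin{proof}[Proof of Theorem \ref{dichotomy}]
Fix $a$, and let $w_n=w_{a,n}$ solve $w_n'=\xi_n(w_n)$ with $w_n(0)=z_a$. In this coordinate $g_n$ becomes $G_n(Z)=Z+1+\varepsilon_n(w_n(Z))$.

\emph{Step 1: the first exit.} For $H>0$ and $n$ large, let $I^H_{r,n}$ be the transversal traced by $z_r$ under the flow of $\xi_n$ for the times $iy$, $|y|\leq H$. We call $y$ the height. Follow the trajectory $w_n(t)$, $t\geq0$, while it remains in $D$. Suppose two consecutive crossings of $I^H_{r,n}$ have heights $y_1$ and then $y_2$. The arc between them and a piece of the transversal bound a closed Jordan domain in $D$, which is forward or backward invariant. It is not backward invariant, because the trajectory leaves $D$ in backward time. So it is forward invariant, and it contains the part of the transversal beyond $y_2$. It cannot contain $z_r$, whose forward trajectory leaves $D$. Hence $y_1$ lies between $0$ and $y_2$. The first crossing therefore has the smallest absolute height.

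Pass to a subsequence such that, for some $H_0$ and each $r$, either $I^{H_0}_{r,n}$ is crossed for all $n$, or each $I^H_{r,n}$ is missed for large $n$. Let $\tau_n\leq\infty$ be the first time at which some $I^{H_0}_{r,n}$ is crossed. Then $\tau_n\to\infty$. By the above, for each $H$ and large $n$, no $I^H_{r,n}$ is crossed before $\tau_n$. If $\tau_n$ is finite, we may assume that this crossing occurs for a fixed $r$, at a height $y_n$. With $T_n=\tau_n-iy_n$ we have $w_n(T_n+Z)\to w_r(Z)$. Put $m_n=\lfloor\tau_n\rfloor$. We may assume that $m_n-T_n$ converges to some $\sigma\in\C$.

\emph{Step 2: the trajectory stays near $0$ until it exits.} We claim that for each small $\eta>0$ there is $M$ such that, for large $n$, we have $|w_n(t)|<\eta$ for $M\leq t\leq\tau_n-M$. If not, take $M_i\to\infty$ and counterexamples $n_i$ so large that $|w_{n_i}|<\eta$ on $[M_i,2M_i]$. Let $s_i\leq\tau_{n_i}-M_i$ be the first later time with $|w_{n_i}(s_i)|=\eta$. A limit of the points $w_{n_i}(s_i)$ has its backward $\xi$-trajectory in $\{|z|\leq\eta\}$. This trajectory tends to $0$ along a repelling direction $r'$, so it passes through a point $w_{r'}(iy)$. Then $w_{n_i}$ crosses $I^{|y|+1}_{r',n_i}$ at a time $s_i+O(1)<\tau_{n_i}$, contrary to Step 1.

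Since $\xi(0)=0$, flowing for a bounded complex time keeps points near $0$ close to $0$. So for each $H$ and large $n$, the map $w_n$ extends to $\{-5\leq\Re Z\leq\tau_n+5,\ |\Im Z|\leq H\}$. For each $\eta$ there is $M$ such that, for large $n$,
\begin{equation}\label{middle}
|w_n|<\eta\quad\text{on }\{M\leq\Re Z\leq\tau_n-M,\ |\Im Z|\leq H\}.
\end{equation}

\emph{Step 3: the errors are summable.} Choose $s,\kappa>0$ such that, for large $n$, the map $w_n$ is injective on $[-s,0]\times[-\kappa,\kappa]$ and sends the left side outside $\overline D$. Then $w_n$ is injective on $\{0\leq\Re Z\leq\tau_n,\ |\Im Z|\leq\kappa\}$. Indeed, let $w_n(Z_1)=w_n(Z_2)$ with $\Re Z_1\leq\Re Z_2$, and flow backward for the time $s+\Re Z_1$. The common image is then outside $\overline D$. So both translated points lie in the initial rectangle, and $Z_1=Z_2$.

Since $w_n''/w_n'=\xi_n'(w_n)$ is bounded, the values of $|w_n'|$ on a box $\{|\Re Z-j|\leq1,\ |\Im Z|\leq H\}$ are comparable. The integral of $|w_n'|^2=|\xi_n(w_n)|^2$ over the middle part of the thin strip is the area of its image, which is at most $\pi\eta^2$. By \eqref{err},
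\begin{equation}\label{sum}
\sum_{M+1\leq j\leq\tau_n-M-1}\ \sup_{|\Re Z-j|\leq1,\ |\Im Z|\leq H}|\varepsilon_n(w_n(Z))|\leq C_H\,\eta^2 .
\end{equation}
A $G_n$-orbit visits each box at most three times. So an orbit which enters the middle part at absolute height less than $H-1$ follows the unit translation through all of it, with total error at most $3C_H\eta^2$, provided $\eta$ is small.

\emph{Step 4: conclusion.} If $\tau_n=\infty$, then $a$ is trapped by \eqref{middle} and \eqref{sum}. Suppose $\tau_n$ is finite. For $g$ the error \eqref{err} is $O(|Z|^{-2})$. So we can normalize $\varphi$ and $\Psi$ by
\[
\varphi(w_a(Z))-Z\to0\ \ (\Re Z\to+\infty),\qquad w_r^{-1}(\Psi(w))-w\to\sigma\ \ (\Re w\to-\infty).
\]
Let $z$ lie in a compact subset of the petal, and let $j$ be large. The point $g_n^j(z)$ has coordinate $\varphi(z)+j+o(1)$. By \eqref{sum}, the point $g_n^{m_n-j}(z)$ has coordinate $T_n+\varphi(z)+\sigma-j+o(1)$. Here the errors tend to $0$ when first $n\to\infty$ and then $j\to\infty$. Fix $j_1$ large, apply $g_n^{j-j_1}$, and take these limits. We get $g_n^{m_n-j_1}\to\Psi(\varphi-j_1)$. With \eqref{middle}, this shows that $a$ is open.
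\end{proof}

\subsection{Periodic Ends}
A periodic end may be a parabolic point of $F'$, so the maps $F'_n$ have to be defined on a full neighborhood of it. A periodic end plays the role of a closed chain of homoclinic separatrices bounding a center zone, as in \cite{Di}. We treat upper ends; lower ends are symmetric.

\begin{lemma}\label{center}
Let $a$ be an open petal whose cylinder has a periodic upper end. For each small $\eta>0$ there are arbitrarily large $H$ such that, for large $n$, the map $w_n$ extends to the half-plane above a line through $iH$ of slope $O(1/\tau_n)$. On this half-plane $|w_n|<\eta$, and the integral of $|w_n'|^2$ over its part $-\tau_n\leq\Re Z\leq2\tau_n$ is at most $7\pi\eta^2$.
\end{lemma}
\begin{proof}
Let $r$ be the repelling direction reached from $a$, and let $a_1$ be the attracting direction adjacent to its upper side. The maps $w_r$ and $w_{a_1}$ extend to upper half-planes, where they differ by a translation and tend to $0$ as $\Im Z\to\infty$. The rule $a\mapsto a_1$ commutes with the permutation of the petals by $F$. Since the end is periodic, iterating this rule leads back to $a$ through open petals.

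By \eqref{middle} applied to these petals, $w_n$ continues along any fixed, sufficiently high horizontal band, with $|w_n|<\eta$. It returns to itself after a time $T$ with $\Re T\geq\tau_n-O(1)$ and $\Im T=O(1)$. So for $H$ large, the line $iH+T\mathbb R$ is mapped to a closed trajectory of $T\xi_n$ in $\{|z|<\eta\}$. On the Jordan domain which it bounds, the real flow of $T\xi_n$ is a periodic group of automorphisms, and hence is conjugate to a group of rotations. Thus $w_n$ extends to one side of the line as a universal covering of this domain minus its center. It is the upper side, because $|w_n(0)|=|z_a|>\eta$.

Let $T'=T/m$, $m\geq1$, be the minimal period. Then $w_n(2iH+T')=w_n(2iH)\to w_a(2iH)\neq0$. If $\Re T'\leq\tau_n/2$ along a subsequence, then $T'$ is bounded by \eqref{middle}, which contradicts the univalence of $w_a$. So $w_n$ is at most $7$-to-$1$ on the region in the statement, and the bound on the integral follows.
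\end{proof}

\subsection{Return Maps}
The construction below follows that of Shishikura \cite{Sh}. We consider a level whose petals are all trapped or open.

\begin{proposition}\label{return}
There are holomorphic maps $\Phi_n\to\Phi$, $\Psi_n\to\Psi$ and $F'_n\to F'$, converging locally uniformly on $B$, on the left half-planes, and on $W'^\circ$ respectively, such that $F'_n$ maps only ends to ends and the following holds. Let $C\subset B$, $K'\subset W'^\circ$, and a subset $E$ of the half-planes be compact. Then there is a compact $K\subset W^\circ$, omitting an open subset of each sphere, with these properties for large $n$. Let $x\in C$, and suppose that $y_i=(F'_n)^i(\Phi_n(x))$ lies in $K'$ for $0\leq i<l$.
\begin{itemize}
\item[i.] If $l=\infty$, the $F_n$-orbit of $x$ stays in $K$.
\item[ii.] If $l<\infty$ and $w\in E$ is a lift of $y_l$, then $F_n^t(x)=\Psi_n(w)$ for an integer $t$ which is locally constant in $(x,w)$. The orbit stays in $K$ up to time $t$.
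\item[iii.] These orbits avoid the fixed points of the maps $g_n$ near the parabolic cycles. They consist of \emph{passages}, one for each $y_i$, and of pieces of bounded length before, between and after them. Points of the $i$-th passage tend to the parabolic cycle, as $n\to\infty$, if $y_i$ tends to an end, or if their times are at unbounded distance from both its first and its last time.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1: perturbed cylinders.} Let $a$ be a chosen open petal, and let $\ell_n$ be the segment $i(-H_n^-,H_n^+)$. We take $H_n^\pm=\infty$ if the corresponding end is periodic, and $H_n^\pm\to\infty$ slowly otherwise. By Lemma \ref{center}, $G_n$ is defined within distance $4$ of $\ell_n$, and it is $C^1$-close to the unit translation. Gluing the sides of the region between $\ell_n$ and $G_n(\ell_n)$ gives an annulus. It has a puncture where $H_n^\pm=\infty$, since linear interpolation between the two sides is quasiconformal.

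Let $V_n$ be the interior of the union of this region and its image under $G_n$. Uniformizing the annulus as a straight subannulus of $\C/\Z$ gives a univalent map $\varphi_n$ on $V_n$ with $\varphi_n\circ G_n=\varphi_n+1$. We normalize it by $\varphi_n(1)=\varphi(w_a(1))$. These maps form a normal family. Any limit induces an injective map of the whole cylinder of $a$ into $\C/\Z$, which must be a translation. So $\varphi_n\to\varphi\circ w_a$. We call $Z\in V_n$ a \emph{representative} of the point $\varphi_n(Z)\bmod1$ of $X'$.

Extend $\varphi_n\circ w_n^{-1}\bmod 1$ to compact subsets of $B$ by $\Phi_n\circ F_n=\Phi_n$, using boundedly many iterates. Define
\[
\Psi_n(\varphi_n(Z)-j)=g_n^{m_n-j}(w_n(Z)),\qquad F'_n=\Phi_n\circ\Psi_n .
\]
By Theorem \ref{dichotomy}, these maps converge as stated, away from the ends.

\emph{Step 2: extension to the periodic ends.} Suppose the upper end of $a$ is periodic. By Lemma \ref{center} and the mean value inequality, the estimate \eqref{sum} holds with the suprema taken over $\Im Z\geq2H$, for all $j$ from $-O(1)$ to $\tau_n+O(1)$, with a constant independent of $H$. So $G_n$-orbits starting in $V_n$ above height $3H$ follow the unit translation for $m_n+O(1)$ steps, with error $O(\eta^2)$.

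In this region, the coordinates given by $w_{a,n}$ and $w_{a_1,n}$ differ by a translation by $T_n+O(1)$. Some iterate $F^e$ carries $a_1$ to a chosen petal $a'$, whose upper end is also periodic. By \eqref{sym}, $F_n^e$ has derivative $1+O(|w'_{a_1,n}|^2)$ in the coordinates of $a_1$ and $a'$. The area bound of Lemma \ref{center} shows that it is within $O(\eta^2)$ of a bounded translation on high vertical half-strips of bounded width.

Hence the orbit of each high representative for $a$ joins, after $pm_n+O(1)$ steps, the orbit of a representative for $a'$, and the two heights differ by a bounded amount. On compact sets this is the relation which defines $F'_n$. So $F'_n$ extends to a fixed punctured neighborhood of the end, with values in a punctured neighborhood of its image. The singularity is removable, and $F'_n\to F'$ there by the maximum principle. By Hurwitz's theorem, $F'_n$ maps the end to an end.

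\emph{Step 3: orbits.} Fix an integer $b$, large in terms of $C$, $K'$ and $E$. The passage of a representative $Z$ is the $F_n$-orbit from $g_n^b(w_n(Z))$ to $g_n^{m_n-b}(w_n(Z))$. Choose representatives $Z_i$ of the points $y_i$. By construction, boundedly many steps lead from $x$ to the passage of $Z_0$, from each passage to the next, and from the passage of $Z_l$ to $\Psi_n(w)$. All these points lie in the union $K$ of a compact subset of $B$ and of small closed disks around the parabolic cycles. This proves i.

The total time $t$ is a sum of terms, attached to $(x,Z_0)$, to the pairs $(Z_i,Z_{i+1})$, and to $(Z_l,w)$. Each term is locally constant. Replacing $Z_i$ by $G_n(Z_i)$ adds $p$ to one term and subtracts it from the next. So $t$ does not depend on the representatives, and it is locally constant. This proves ii.

Finally, no point $w_n(Z)$ is a zero of $\xi_n$, so the orbit cannot have landed on a fixed point of $g_n$ near a parabolic cycle. The last claim of iii follows from \eqref{middle} and Lemma \ref{center}.
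\end{proof}

\begin{thebibliography}{BEE}
\bibitem[As]{As} M. Astorg. Summability condition and rigidity for finite type maps. arXiv:1602.05172.
\bibitem[Bea]{Bea} A. Beardon. \emph{The Geometry of Discrete Groups}. Springer, 1983.
\bibitem[Ber]{Be} L. Bers. An approximation theorem. \emph{J. Analyse Math.} 14 (1965), 1--4.
\bibitem[BEE]{BEE} X. Buff, J. \'Ecalle and A. Epstein. Limits of degenerate parabolic quadratic rational maps. \emph{Geom. Funct. Anal.} 23 (2013), 42--95.
\bibitem[BT]{BT} X. Buff and Tan Lei. Dynamical convergence and polynomial vector fields. \emph{J. Differential Geom.} 77 (2007), 1--41.
\bibitem[Di]{Di} K. Dias. On parameter space of complex polynomial vector fields in $\C$, with an appendix by K. Dias and Tan Lei. arXiv:1406.4117.
\bibitem[Do]{Do} A. Douady. Does a Julia set depend continuously on the polynomial? \emph{Proc. Sympos. Appl. Math.} 49 (1994), 91--138.
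\bibitem[E1]{E1} A. Epstein. \emph{Towers of Finite Type Complex Analytic Maps}. PhD thesis, CUNY, 1993.
\bibitem[E2]{E2} A. Epstein. Geometric limits in holomorphic dynamics. Lectures, Toulouse, 2010.
\bibitem[GL]{GL} F. Gardiner and N. Lakic. \emph{Quasiconformal Teichm\"uller Theory}. Amer. Math. Soc., 2000.
\bibitem[H]{H} J. Hubbard. Limiting dynamics of conformal dynamical systems. Lecture, Gyeongju, 2014.
\bibitem[K]{K} A. Kapiamba. An optimal Yoccoz inequality for near-parabolic quadratic polynomials. arXiv:2103.03211.
\bibitem[La]{La} P. Lavaurs. \emph{Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}. Thesis, Orsay, 1989.
\bibitem[Mc]{Mc} C. McMullen. Hausdorff dimension and conformal dynamics II: Geometrically finite rational maps. \emph{Comment. Math. Helv.} 75 (2000), 535--593.
\bibitem[Mi]{Mi} J. Milnor. \emph{Dynamics in One Complex Variable}, third edition. Princeton University Press, 2006.
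\bibitem[O]{O} R. Oudkerk. The parabolic implosion: Lavaurs maps and strong convergence for rational maps. \emph{Contemp. Math.} 303 (2002), 79--105.
\bibitem[PZ]{PZ} C. L. Petersen and S. Zakeri. Buff forms and invariant curves of near-parabolic maps. arXiv:2412.17125.
\bibitem[R]{R} J. Rib\'on. Modulus of analytic classification for unfoldings of resonant diffeomorphisms. \emph{Mosc. Math. J.} 8 (2008), 319--395.
\bibitem[Sh]{Sh} M. Shishikura. Bifurcation of parabolic fixed points. In \emph{The Mandelbrot Set, Theme and Variations}, Cambridge University Press, 2000, 325--363.
\bibitem[Su]{Su} D. Sullivan. Quasiconformal homeomorphisms and dynamics I. \emph{Ann. of Math.} 122 (1985), 401--418.
\bibitem[W]{W} X. Wang. Continuity of Julia sets and invariant rays. arXiv:2602.20588.
\end{thebibliography}
\end{document}
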